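\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title[Large-data modified scattering]{The Global Relation and Large-Data Modified Scattering for Perturbed Cubic Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
Solutions of the one-dimensional defocusing cubic Schr\"odinger equation behave for large time like free waves with a logarithmic phase correction. For general large data this is known only for the integrable equation and for sufficiently small perturbations of it. Here we prove it, with convergence in $L^2$, when neither the data nor the perturbation is small. The result applies to every solution of finite energy and finite variance. It covers the defocusing cubic-quintic equation, the cubic equation with a decaying repulsive potential or a repulsive delta potential, and the same equations on star graphs. The proof treats each half-line as a boundary value problem all of whose boundary values are unknown. The global relation of the unified method, used on a suitably chosen contour, shows that the spectral function of the half-line converges as $t\to\infty$. An analysis of the direct spectral problem then recovers the solution from this limit. No Riemann-Hilbert problem is needed.
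\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the long-time behavior of large solutions of the defocusing cubic nonlinear Schr\"odinger (NLS) equation when its integrability is broken. The model problem is
\begin{equation}\label{line}
iu_t+u_{xx}=2|u|^2u+\mu|u|^pu+\bigl(V(x)+\alpha\delta_0\bigr)u,\qquad x\in\R,
\end{equation}
where $\mu,\alpha\ge0$, $p>3$, and $V$ is a decaying repulsive potential. One expects {\it modified scattering}, i.e.\ the existence of a function $W$ such that
\begin{equation}\label{ms}
u(x,t)\approx t^{-1/2}\,W(x/t)\,e^{\frac{ix^2}{4t}-2i|W(x/t)|^2\log t},\qquad t\to\infty.
\end{equation}
We prove that (\ref{ms}) holds in $L^2$ for {\it every} initial datum $u_0\in H^1$ with $xu_0\in L^2$, and that the same is true on star graphs (theorem \ref{main}).

For the integrable equation, (\ref{ms}) was found by Zakharov and Manakov \cite{ZM}, and it was proved for this class of data by Deift and Zhou \cite{DZ03}. For small data integrability is not needed. See \cite{HN} for power nonlinearities, \cite{N,GPR,CP} for potentials, \cite{MMS} for the delta potential, and \cite{P} for recent progress on non-generic potentials. For large data the closest result is \cite{DZ02}, where (\ref{ms}) is proved for $V=0$, $\alpha=0$, $p>7/2$, and $\mu$ smaller than a constant depending on the data. Other large-data results require a symmetry which restores integrability \cite{DP}, special rapidly oscillating data \cite{CN}, or an assumed bound on the supremum norm of the solution \cite{GO}. The converse problem of constructing a solution with prescribed $W$ is studied in \cite{O,KM,SW}, and on star graphs in \cite{AIMMU}. To our knowledge, (\ref{ms}) was open for general large data in each of the following cases: the cubic-quintic equation, a nonzero repulsive potential, the delta potential, and the Kirchhoff graph with three or more edges. Our result is the long-range counterpart of the theorem of Tsutsumi and Yajima \cite{TY}, which gives scattering in $L^2$ for large data and short-range nonlinearities.

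The main tool comes from the unified method of \cite{F}, in the form used by Lenells and Fokas \cite{LF} for non-linearizable problems on an interval. The {\it global relation} expresses the spectral functions of the solution at time $t$ in terms of those at an earlier time and of the boundary values in between. It holds whatever the boundary conditions are, and the difficulty is to eliminate the unknown boundary values from it. The long-time analysis on the half-line in \cite{FIS} assumes that these values decay rapidly; decay is proved for certain Dirichlet problems in \cite{AK}. The method was formulated on star graphs in \cite{Cau}. In our problem no boundary value is known, and the global relation contains a source term.

The proof has three ingredients. $(a)$ The pseudoconformal identity provides, in each dyadic time interval, a line $x=X$ on which the Dirichlet and Neumann values are small. $(b)$ We use the global relation on this line. After the first term of the large $k$ asymptotics of the eigenfunction is subtracted, the boundary values contribute a summable error. Hence the spectral function has a limit, and this limit has some regularity. $(c)$ We compute the spectral function at a large time directly from the solution, and invert the resulting formula. The idea of $(c)$ is that of \cite{ZM}, where the form (\ref{ms}) is assumed; here only the pseudoconformal bound is used.

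Section \ref{prelim} introduces the spectral functions and the global relation. In section \ref{limitsec} we carry out steps $(a)$ and $(b)$. In section \ref{mainsec} we state the main theorem, carry out step $(c)$, and compare the result with the known formulas for the integrable and the linear equations. The a priori estimates and a classical model problem are treated in the appendices.

We stress that our conclusion is convergence in $L^2$, without a rate. Under its smallness assumption, \cite{DZ02} also gives pointwise asymptotics and the bound $\|u(t)\|_\infty\le Ct^{-1/2}$. We do not prove these, and we do not treat $2<p\le3$.

\section{Preliminaries}\label{prelim}
Let $\Gamma$ consist of $n\ge1$ copies of $[0,\infty)$ joined at $x=0$. For $u=(u_1,\dots,u_n)$ we consider
\begin{subequations}\label{nls}
\begin{align}
&i\partial_tu_j+\partial_x^2u_j=2|u_j|^2u_j+\mu|u_j|^pu_j+V_j(x)u_j,\qquad x>0,\\
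&u_1(0,t)=\dots=u_n(0,t)=:u(0,t),\qquad \sum_{j=1}^n\partial_xu_j(0,t)=\alpha u(0,t),
\end{align}
\end{subequations}
under the assumptions
\begin{equation}\label{hyp}
\begin{gathered}
\alpha\ge0,\qquad\mu\ge0,\qquad p>3,\\
V_j\in C^1[0,\infty),\qquad V_j'\le0,\qquad 0\le V_j(x)\le C(1+x)^{-4}.
\end{gathered}
\end{equation}
Equation (\ref{line}) is the case $n=2$, with $u_1(x)=u(x)$ and $u_2(x)=u(-x)$.

Functions in $H^1(\Gamma)$ are by definition continuous at the vertex. Let $\Sigma=\{f\in H^1(\Gamma):xf\in L^2(\Gamma)\}$. The linear part of (\ref{nls}) is a nonnegative self-adjoint operator $H$ with form domain $H^1(\Gamma)$, and the nonlinearity is locally Lipschitz on this space. The standard theory (see \cite{Caz}, and \cite{ACFN} for graphs) therefore gives the following. Each $u_0\in H^1(\Gamma)$ generates a unique solution $u\in C([0,\infty);H^1(\Gamma))$, which depends continuously on $u_0$. It conserves $\|u\|_2$ and the energy $\|u_x\|_2^2+\mathcal P$, where
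\[
\mathcal P(t)=\alpha|u(0,t)|^2+\int_\Gamma\Bigl(V|u|^2+|u|^4+\frac{2\mu}{p+2}|u|^{p+2}\Bigr)dx.
\]
If $u_0\in D(H)$, then $u\in C_tD(H)\cap C^1_tL^2$; we call such solutions {\it regular}. If $u_0\in\Sigma$, then $u\in C_t\Sigma$ and
\begin{equation}\label{variance}
\frac{d}{dt}\|xu\|_2^2=4\int_\Gamma x\im(\bar uu_x)\,dx.
\end{equation}
From now on $0\ne u_0\in\Sigma$. Constants may depend on $u_0$ and on the equation.

\subsection{A priori estimates}
For $t\ge1$ define $w$ and $\eps$ by
\begin{equation}\label{wdef}
u(x,t)=t^{-1/2}e^{\frac{ix^2}{4t}}\,w(x/t,t),\qquad \eps(t)=t^{-1/2}\|w_y(\cdot,t)\|_{L^2(\Gamma)}.
\end{equation}
Then $\|w(t)\|_2=\|u_0\|_2$ and $\|w(t)\|_4^4=t\|u(t)\|_4^4$.

\begin{lemma}\label{apriori}
For $1\le t\le t'\le2t$,
\begin{subequations}
\begin{align}
&\int_1^\infty\eps(s)^2\,\frac{ds}{s}<\infty,\label{diss}\\
&\|w(t)\|_4+\|yw(t)\|_2\le C,\qquad \|u(t)\|_\infty\le Ct^{-1/3},\label{bounds}\\
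&\int_{x<3t^{3/5}}\bigl(|u_x|^2+|u|^4\bigr)(x,t)\,dx\le C/t,\label{local}\\
&\|w(t')-w(t)\|_2^2\le C(t'-t)/t.\label{equi}
\end{align}
\end{subequations}
\end{lemma}
The proof is given in appendix \ref{aprioriapp}.

\subsection{Eigenfunctions and spectral functions}
Let $\sigma_3=\operatorname{diag}(1,-1)$. For $\delta\in\R$, $\beta\in\C$, and $|a|^2-|b|^2=1$, write
\[
\Lambda(\delta,\beta)=\begin{pmatrix}i\delta&\beta\\ \bar\beta&-i\delta\end{pmatrix},\qquad
M=\begin{pmatrix}\bar a&b\\ \bar b&a\end{pmatrix}\in SU(1,1).
\]
We describe $M$ by the bounded coordinates
\[
S(M)=(r,\tau,\ell)=\bigl(b/\bar a,\;1/\bar a,\;\bar b/\bar a\bigr),\qquad |r|^2=|\ell|^2=1-|\tau|^2.
\]
For real $\vartheta_1,\vartheta_2$ we have
\begin{equation}\label{phase}
r\bigl(e^{i\vartheta_1\sigma_3}Me^{-i\vartheta_2\sigma_3}\bigr)=e^{2i\vartheta_2}r(M).
\end{equation}
In these coordinates the equation $M'=\Lambda(\delta,\beta)M$ reads
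\begin{equation}\label{ric}
r'=\beta\tau^2,\qquad \tau'=-(i\delta+\beta\ell)\tau,\qquad \ell'=\bar\beta-2i\delta\ell-\beta\ell^2,
\end{equation}
and the product $M=M_1M_2$ is given by
\begin{equation}\label{prod}
r=r_2+\frac{r_1\tau_2^2}{1+r_1\ell_2},\qquad \tau=\frac{\tau_1\tau_2}{1+r_1\ell_2},\qquad \ell=\ell_1+\frac{\ell_2\tau_1^2}{1+r_1\ell_2}.
\end{equation}

Fix an edge, write $q=u_j$, and drop the index from $V_j$ and $w_j$. For $k\in\R$ let $\theta=kx+2k^2t$. The two parts of the Lax pair of the cubic equation are
\[
\mathcal A=\Lambda\bigl(0,qe^{2i\theta}\bigr),\qquad \mathcal B=\Lambda\bigl(-|q|^2,(2kq+iq_x)e^{2i\theta}\bigr).
\]
A direct computation gives
\begin{equation}\label{curv}
\mathcal A_t-\mathcal B_x+[\mathcal A,\mathcal B]=\Lambda(0,Fe^{2i\theta}),
\end{equation}
where
\[
F=q_t-iq_{xx}+2i|q|^2q=-i(\mu|q|^p+V)q.
\]
Since $q(\cdot,t)\in L^1$, there is a unique eigenfunction $\Psi(x,t,k)\in SU(1,1)$ with
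\[
\Psi_x=\mathcal A\Psi,\qquad \Psi\to I\quad\text{as }x\to+\infty.
\]
We write $r(x,t,k)=r(\Psi(x,t,k))$, and we call $r(0,t,k)$ the {\it spectral function} of the edge at time $t$.

\subsection{The global relation}
For $X\ge0$ and $F\in L^1(X,\infty)$, let
\begin{equation}\label{Ddef}
\mathcal D[F]=-\int_X^\infty\Psi(X)\Psi(x)^{-1}\Lambda\bigl(0,F(x)e^{2i\theta}\bigr)\Psi(x)\,dx,
\end{equation}
where $t$ and $k$ are suppressed. By variation of parameters, this is the derivative of $\Psi(X)$ with respect to $q$ in the direction $F$. Let $E[F]\in\C^3$ be the corresponding derivative of $S(\Psi(X))$.

\begin{lemma}\label{GRlemma}
For almost every $X>0$ and all $k\in\R$, the function $t\mapsto\Psi(X,t,k)$ is locally absolutely continuous and satisfies the global relation
\begin{equation}\label{GR}
\Psi_t=\Lambda\bigl(-|g_0|^2,(2kg_0+ig_1)e^{2i\theta}\bigr)\Psi+\mathcal D[F],
\end{equation}
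where $g_0(t)=q(X,t)$, $g_1(t)=q_x(X,t)$, and $F$ is as in (\ref{curv}).
\end{lemma}
\begin{proof}
Suppose first that $u$ is regular. On the interval $[X,L]$, let $\Psi^L$ be the solution of $\Psi^L_x=\mathcal A\Psi^L$ with $\Psi^L(L)=I$. By (\ref{curv}),
\[
\partial_x\bigl[(\Psi^L)^{-1}(\Psi^L_t-\mathcal B\Psi^L)\bigr]=(\Psi^L)^{-1}\Lambda(0,Fe^{2i\theta})\Psi^L.
\]
Integration over $[X,L]$ gives (\ref{GR}) for $\Psi^L$, with the integral in (\ref{Ddef}) stopped at $L$ and with the additional term $-\Psi^L(X)\mathcal B(L)$. As $L\to\infty$ we have $\mathcal B(L)\to0$ locally uniformly in $t$. This proves (\ref{GR}) in time-integrated form.

In general, approximate $u_0$ in $\Sigma$ by data in $D(H)\cap\Sigma$. On bounded time intervals the solutions converge in $C_tH^1$. They are bounded in $\Sigma$ by (\ref{variance}), so they also converge in $C_tL^1$. Along a subsequence, $q_x(X,\cdot)$ converges in $L^2_{\rm loc}$ for almost every $X$. Hence the integrated identity passes to the limit.
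\end{proof}

For $F=0$, the identity on $[X,L]$ is the differential form of the global relation in \cite{LF}. Source terms of the type (\ref{Ddef}) are familiar from perturbation theory \cite{K,DZ02}. We have no useful pointwise bound on $\Psi$, but the next lemma controls the source on average in $k$.

\begin{lemma}\label{source}
Let $q$ be any function in $L^1\cap L^2(X,\infty)$, and let $\mathcal I\subset\R$ be compact. Then
\[
\int_{\mathcal I}|E[F]|\,dk\le C\|F\|_{L^1(X,\infty)},
\]
where $C$ depends only on $\mathcal I$ and on an upper bound for $\|q\|_2$.
\end{lemma}
\begin{proof}
Fix $x>X$ and put $M_1=\Psi(X)\Psi(x)^{-1}$, $M_2=\Psi(x)$. The integrand in (\ref{Ddef}) is the variation of $M_1M_2$ when $M_2$ varies according to (\ref{ric}) with $\delta=0$ and $|\beta|=|F(x)|$. Differentiating (\ref{prod}), we see that its contribution to $|E[F]|$ is at most
\[
C|F(x)|\,\frac{|\tau_1|^2+|\tau_2|^2}{|1+r_1\ell_2|^2}\le 2C|F(x)|\,\mathcal N(x,k),\qquad
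\mathcal N=\frac{1-|r_1\ell_2|^2}{|1+r_1\ell_2|^2}.
\]
It remains to bound $\int_{\mathcal I}\mathcal N\,dk$ uniformly in $x$.

We have $r_1\ell_2=m_1m_2$, where the Weyl functions $m_1=e^{-2i\theta}r_1$ and $m_2=e^{2i\theta}\ell_2$ satisfy
\begin{align*}
\partial_xm_1&=-2ikm_1-q+\bar qm_1^2, & m_1(X)&=0,\\
\partial_xm_2&=2ikm_2+\bar q-qm_2^2, & m_2(\infty)&=0.
\end{align*}
For $\im k\le0$, the first equation preserves the open unit disc as $x$ increases, and the second does so as $x$ decreases. Hence $m_1$ and $m_2$ extend analytically to the lower half-plane, continuously up to $\R$, with modulus less than one. At $k=-i\gamma$, where $\gamma\ge4\|q\|_2^2+1$ is fixed,
\[
|m_1|\le2\int_X^xe^{-2\gamma(x-x')}|q(x')|\,dx'\le\gamma^{-1/2}\|q\|_2\le\tfrac12.
\]
Thus $\mathcal N$ is the boundary value of the positive harmonic function $\re\frac{1-m_1m_2}{1+m_1m_2}$, which is at most $3$ at $-i\gamma$. Such a function dominates the Poisson integral of its boundary values, so
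\[
\frac1\pi\int_\R\frac{\gamma\,\mathcal N(x,k)}{k^2+\gamma^2}\,dk\le3.\qedhere
\]
\end{proof}

\subsection{Nonresonant asymptotics}
The following lemma will be applied to both parts of the Lax pair. It rests on a change of variables of Harris-Lutz type \cite{HL}.

\begin{lemma}\label{avg}
Let $M$ be an absolutely continuous curve in $SU(1,1)$, defined on a compact interval $J$. Suppose that $S(M)$ satisfies (\ref{ric}) up to an additive error $E$, where $\delta,\beta,E\in L^1(J)$. Let $\eta$ be absolutely continuous with $|\eta|\le\frac12$, put $f=\beta-\eta'$, and define
\begin{gather*}
A=\sup_{s,s'\in J}\Bigl|\int_s^{s'}f\Bigr|,\qquad B=\int_J\bigl(|\delta|+|\eta\beta|+|f|\bigr),\\
D=\int_J|\eta|\bigl(|\delta|+|\eta\beta|+|f|\bigr)+\int_J|E|.
\end{gather*}
Then, for $s_1,s_2\in J$ and with an absolute constant $C$,
\begin{equation}\label{avg1}
|r(s_2)-r(s_1)|\le C\bigl(\|\eta\|_\infty+A(1+B)+D\bigr).
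\end{equation}
If $E=0$ and $\vartheta=\int_{s_1}^{s_2}(\delta+\im(\beta\bar\eta))$, then also
\begin{equation}\label{avg2}
\bigl\|M(s_2)M(s_1)^{-1}-e^{i\vartheta\sigma_3}\bigr\|\le Ce^{CB}\bigl(\|\eta\|_\infty+A+D\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Put
\[
\tilde M=GM,\qquad G=(1-|\eta|^2)^{-1/2}\begin{pmatrix}1&-\eta\\-\bar\eta&1\end{pmatrix}.
\]
By (\ref{prod}), $S(\tilde M)$ is a smooth function of $S(M)$ and $\eta$ with bounded derivatives. Hence $|S(\tilde M)-S(M)|\le C|\eta|$, and $S(\tilde M)$ satisfies (\ref{ric}) up to an error of size $C|E|$, with the coefficients of $G'G^{-1}+G\Lambda(\delta,\beta)G^{-1}$. These are
\[
\tilde\beta=\frac{f+2i\delta\eta-\eta^2\bar\beta}{1-|\eta|^2},\qquad
\tilde\delta=\frac{(1+|\eta|^2)\delta+\im((\beta+f)\bar\eta)}{1-|\eta|^2}.
\]
Consequently
\[
\int_J\bigl(|\tilde\beta|+|\tilde\delta|\bigr)\le CB,\qquad
\int_J\bigl(|\tilde\beta-f|+|\tilde\delta-\delta-\im(\beta\bar\eta)|\bigr)\le CD.
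\]

In proving (\ref{avg1}) we may assume $A\le1$, because $|r|<1$. We have $\tilde r(s_2)-\tilde r(s_1)=\int_{s_1}^{s_2}f\tilde\tau^2+O(D)$. An integration by parts bounds the integral by $A(1+2\int_J|\tilde\tau'|)\le CA(1+B+D)$. This gives (\ref{avg1}).

For (\ref{avg2}), write $\tilde M(s)\tilde M(s_1)^{-1}=e^{i\tilde\vartheta(s)\sigma_3}N(s)$ with $\tilde\vartheta(s)=\int_{s_1}^s\tilde\delta$. Then $N'=\Lambda(0,P')N$ and $N(s_1)=I$, where $P(s)=\int_{s_1}^s\tilde\beta e^{-2i\tilde\vartheta}$. Integration by parts gives $|P|\le C(A(1+B)+D)$, and Gronwall's inequality gives $\|N\|_\infty+\|N'\|_{L^1}\le Ce^{CB}$. The claim now follows from $G=I+O(|\eta|)$, $\tilde\vartheta(s_2)=\vartheta+O(D)$, and
\[
N(s_2)-I=\Lambda(0,P(s_2))N(s_2)-\int_{s_1}^{s_2}\Lambda(0,P)N'.\qedhere
\]
\end{proof}

We will estimate $A$ by Carleson's theorem \cite{Car}, in the following form (see \cite{LT}):
\begin{equation}\label{carleson}
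\int_\R\,\sup_{s<s'}\Bigl|\int_s^{s'}h(y)e^{i\xi y}dy\Bigr|^2d\xi\le C\|h\|_2^2,\qquad h\in L^2(\R).
\end{equation}
The use of maximal Fourier estimates to control eigenfunctions for most values of the spectral parameter follows Christ and Kiselev \cite{CK}.

\section{The limit of the spectral function}\label{limitsec}
The next theorem eliminates the unknown boundary values from the global relation in the limit $t\to\infty$.

\begin{theorem}\label{limit}
Let $\kappa=\min\{\frac1{10},\frac{p-3}3\}$. There is a measurable function $r_\infty$ on $(-\infty,0)$, with $|r_\infty|\le1$, such that for every compact interval $\mathcal I\subset(-\infty,0)$,
\begin{subequations}
\begin{align}
&\int_{\mathcal I}|r(0,t,k)-r_\infty(k)|\,dk\le C_{\mathcal I}\,t^{-\kappa}, && t\ge1,\label{rconv}\\
&\int_{\mathcal I}\bigl||r_\infty(k-h)|-|r_\infty(k)|\bigr|\,dk\le C_{\mathcal I}\,h^{\kappa/4}, && 0<h\le1.\label{rreg}
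\end{align}
\end{subequations}
\end{theorem}
\begin{proof}
By summation over dyadic intervals, (\ref{rconv}) will follow if we show that for large $T$,
\begin{equation}\label{dyadic}
\int_{\mathcal I}|r(0,t,k)-r(0,T,k)|\,dk\le CT^{-\kappa},\qquad T\le t\le2T.
\end{equation}
Let $R=T^{3/5}$ and $\mathfrak e=|q_x|^2+|q|^4$. By (\ref{local}), $\int_T^{2T}\int_0^{3R}\mathfrak e\,dx\,dt\le C$. We can therefore choose $X\in[R,2R]$ such that lemma \ref{GRlemma} applies and
\begin{equation}\label{choice}
\int_T^{2T}\Bigl(\mathfrak e(X,t)+\int_X^{X+1}\mathfrak e(x,t)\,dx\Bigr)dt\le CT^{-3/5}.
\end{equation}
We follow $r$ along the contour $(0,T)\to(X,T)\to(X,t)\to(0,t)$.

\smallskip
{\it The horizontal sides.} At a fixed time in $[T,2T]$, apply lemma \ref{avg} on $[0,X]$ with
\[
\delta=0,\qquad\beta=qe^{2i\theta},\qquad\eta=\frac{q}{2ik}e^{2i\theta},\qquad f=-\frac{q_x}{2ik}e^{2i\theta},\qquad E=0.
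\]
By (\ref{bounds}) and (\ref{local}), $\|\eta\|_\infty\le CT^{-1/3}$ and $A\le\int|f|\le CR^{1/2}T^{-1/2}=CT^{-1/5}$. Also $B\le C$ and $D\le\|\eta\|_\infty B$. Hence
\begin{equation}\label{horizontal}
|r(0,t,k)-r(X,t,k)|\le CT^{-1/5},\qquad T\le t\le2T,\quad k\in\mathcal I.
\end{equation}

\smallskip
{\it The vertical side.} By (\ref{GR}), lemma \ref{avg} applies on $[T,2T]$ with
\[
\delta=-|g_0|^2,\qquad \beta=(2kg_0+ig_1)e^{2i\theta},\qquad E=E[F].
\]
The large $k$ asymptotics of the eigenfunctions \cite{LF} suggest the choice $\eta=g_0e^{2i\theta}/(2ik)$. We do not control $g_0'$, so we first average in space. Fix $\phi\in C_c^\infty(0,1)$ with $\int\phi=1$, and put
\[
g(t)=\int\phi(x-X)q(x,t)\,dx,\qquad\eta=\frac{g}{2ik}e^{2i\theta}.
\]
Then $\|\eta\|_\infty\le CT^{-1/3}$ and
\[
f=\Bigl(2k(g_0-g)+ig_1-\frac{g'}{2ik}\Bigr)e^{2ikX+4ik^2t}.
\]
We have $|g_0-g|\le C\int_X^{X+1}|q_x|\,dx$. The equation for $q$, one integration by parts, and the boundedness of $q$ give
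\[
|g'|\le C\int_X^{X+1}\bigl(|q_x|+|q|^2\bigr)dx+CX^{-4}.
\]
By (\ref{choice}), each of the functions $g_0-g$, $g_1$, $g'$ thus has norm at most $CT^{-3/10}$ in $L^2(T,2T)$. None of them depends on $k$. Using (\ref{carleson}) with $\xi=4k^2$, we obtain
\begin{equation}\label{Abound}
\|f\|_{L^2(T,2T)}\le CT^{-3/10},\qquad \|A\|_{L^2(\mathcal I)}\le CT^{-3/10}.
\end{equation}

Let $g_*=|g_0|+|g|$. By (\ref{choice}) and H\"older's inequality,
\[
\int_T^{2T}g_*^4\le CT^{-3/5},\qquad\int_T^{2T}g_*^3\le CT^{-1/5},\qquad\int_T^{2T}g_*^2\le CT^{1/5}.
\]
Therefore
\begin{align*}
B&\le C\int_T^{2T}\bigl(g_*^2+g_*|g_1|+|f|\bigr)\le CT^{1/5},\\
D&\le C\int_T^{2T}\bigl(g_*^3+g_*|g_1|+g_*|f|\bigr)+\int_T^{2T}|E|\le CT^{-1/5}+\int_T^{2T}|E|.
\end{align*}
Moreover, by (\ref{bounds}),
\[
\|F\|_{L^1(X,\infty)}\le\mu\|q\|_\infty^{p-3}\|q\|_4^4+CX^{-3}\le CT^{-1-\frac{p-3}{3}}+CT^{-9/5},
\]
so lemma \ref{source} gives $\int_{\mathcal I}\int_T^{2T}|E|\,dt\,dk\le CT^{-\kappa}$. We insert these bounds and (\ref{Abound}) in (\ref{avg1}) and find
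\[
\int_{\mathcal I}|r(X,t,k)-r(X,T,k)|\,dk\le C\bigl(T^{-\frac3{10}+\frac15}+T^{-\frac15}+T^{-\kappa}\bigr)\le CT^{-\kappa}.
\]
Together with (\ref{horizontal}), this proves (\ref{dyadic}) and hence (\ref{rconv}).

\smallskip
{\it Regularity.} Multiplying $q$ by a constant phase does not change $|r|$. Hence $|r(0,t,k-h)|$ is the modulus at $k$ of the spectral function of $qe^{-2ihx}$. On the line segment joining $q$ to $qe^{-2ihx}$ the $L^2$ norm is at most $\|q\|_2$. Integrating the estimate of lemma \ref{source} along this segment, with $X=0$, we get
\begin{align*}
\int_{\mathcal I}\bigl||r(0,t,k-h)|-|r(0,t,k)|\bigr|\,dk&\le C\|(e^{-2ihx}-1)q\|_1\\
&\le Ch^{1/2}\|xq\|_2\le Ch^{1/2}t.
\end{align*}
By (\ref{rconv}), the left side of (\ref{rreg}) is thus at most $C(t^{-\kappa}+h^{1/2}t)$. Take $t=h^{-1/4}$.
\end{proof}

\section{Modified scattering}\label{mainsec}
Three definitions are needed in this section.
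\begin{itemize}
\item For $c\in\C$ and $\nu=2|c|^2$, let
\begin{equation}\label{Rdef}
\mathcal R(c)=-2\sqrt\pi\,e^{i\pi/4}\,\frac{2^{-i\nu}e^{-\pi\nu/2}}{\Gamma(1+i\nu)}\;c,
\end{equation}
where $\Gamma(\cdot)$ is the Gamma function. Since $|\Gamma(1+i\nu)|^2=\pi\nu/\sinh\pi\nu$,
\[
|\mathcal R(c)|^2=1-e^{-4\pi|c|^2},\qquad \mathcal R(e^{i\vartheta}c)=e^{i\vartheta}\mathcal R(c).
\]
Thus $\mathcal R$ is a homeomorphism of $\C$ onto the open unit disc.
\item For $v>0$ and $t\ge1$, let
\[
\Phi(v,t)=4\int_{t^{-1/2}}^\infty|w(v+h,t)|^2\,\frac{dh}{h}.
\]
\item A sequence $t_m\to\infty$ is called {\it good} if $\eps(t_m)\to0$. Good sequences exist by (\ref{diss}).
\end{itemize}

\begin{theorem}\label{main}
Assume (\ref{hyp}), and let $u$ be the solution of (\ref{nls}) with arbitrary initial datum $u_0\in\Sigma$. Then there is $W\in L^2(\Gamma)\cap L^4(\Gamma)$, with $\|W\|_2=\|u_0\|_2$, such that
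\begin{equation}\label{result}
\lim_{t\to\infty}\Bigl\|u(x,t)-t^{-1/2}\,W(x/t)\,e^{\frac{ix^2}{4t}-2i|W(x/t)|^2\log t}\Bigr\|_{L^2(\Gamma)}=0.
\end{equation}
On each edge, the function $r_\infty$ of theorem \ref{limit} satisfies $|r_\infty|<1$ almost everywhere, and for almost every $v>0$,
\begin{subequations}\label{formulas}
\begin{align}
W(v)&=e^{-i\chi(v)}\,\mathcal R^{-1}\bigl(r_\infty(-v/4)\bigr),\\
\chi(v)&=4\int_0^\infty\bigl(\rho(v+h)-\rho(v)\mathbf 1_{\{h<1\}}\bigr)\frac{dh}{h},\label{chi}\\
\rho(v)&=|W(v)|^2=-\frac1{4\pi}\log\bigl(1-|r_\infty(-v/4)|^2\bigr).\label{rho}
\end{align}
\end{subequations}
\end{theorem}

\begin{remark}\upshape
The choice $n=2$, $V=0$, $\alpha=0$ gives the equation of \cite{DZ02} for all $\mu\ge0$ and $p>3$; the cubic-quintic equation is the case $p=4$. The choice $\mu=0$, $V=0$, $\alpha=0$ gives the cubic equation on the Kirchhoff star graph. No symmetry of the data is assumed, and a resonance at zero energy is allowed.
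\end{remark}

\noindent{\it Proof of theorem \ref{main}.} We work on one edge. The first step is to express the spectral function at a large time in terms of $w$.

\begin{lemma}\label{direct}
Along every good sequence,
\[
r(0,t,-v/4)-\mathcal R\bigl(w(v,t)e^{i\Phi(v,t)}\bigr)\to0
\]
in measure on compact subsets of $\{v>0\}$.
\end{lemma}
\begin{proof}
Let $v$ range over a compact interval in $(0,\infty)$, and assume $\eps=\eps(t)\le1$. Put
\[
k=-\frac v4,\qquad z=\frac{x-vt}{\sqrt t},\qquad\omega(z)=w\Bigl(v+\frac z{\sqrt t},t\Bigr),\qquad c=\omega(0)=w(v,t).
\]
Since $\frac{x^2}{4t}+2\theta=\frac{z^2}{4}$, the $x$-part of the Lax pair becomes
\begin{equation}\label{zeq}
\Psi_z=\Lambda\bigl(0,\omega(z)e^{iz^2/4}\bigr)\Psi,\qquad z\ge-v\sqrt t.
\end{equation}

We first discard a small set of velocities. Let $\mathcal M$ be the centered Hardy-Littlewood maximal operator, acting on functions extended by zero to $y<0$. Let
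\[
A^*(v)=\sup_{z_1,z_2}\Bigl|\int_{z_1}^{z_2}\omega'e^{iz^2/4}dz\Bigr|=\sup_{y_1,y_2\ge0}\Bigl|\int_{y_1}^{y_2}w_ye^{ity^2/4}e^{-itvy/2}dy\Bigr|.
\]
By (\ref{carleson}), $\|A^*\|_2\le C\eps$. Fix $\lambda\ge1$. By this bound and the weak type $(1,1)$ of $\mathcal M$, the inequalities
\[
\mathcal M(|w|^2)(v)\le\lambda,\qquad\mathcal M(t^{-1}|w_y|^2)(v)\le\eps,\qquad A^*(v)\le1
\]
hold outside a set of measure $C(\lambda^{-1}+\eps)$. We consider only such $v$, and in the rest of this proof constants may depend on $\lambda$. We have $|c|^2\le\lambda$ and, for all $Z>0$,
\[
\int_{|z|<Z}|\omega|^2\le2\lambda Z,\qquad\int_{|z|<Z}|\omega'|^2\le2\eps Z.
\]
By the Cauchy-Schwarz inequality it follows that
\begin{equation}\label{omega}
|\omega(z)|^2\le C(1+|z|),\qquad|\omega(z)-c|\le\sqrt{2\eps}\,|z|.
\end{equation}

Let $K$ be large, and let $t$ be so large that $v\sqrt t>K$. On an interval contained in $\{Z\le|z|\le2Z\}$, with $Z\ge K$, we apply lemma \ref{avg} to (\ref{zeq}) with
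\[
\eta=\frac{2\omega}{iz}e^{iz^2/4},\qquad f=2i\Bigl(\frac{\omega'}{z}-\frac{\omega}{z^2}\Bigr)e^{iz^2/4},\qquad\im(\beta\bar\eta)=\frac{2|\omega|^2}{z}.
\]
The preceding bounds give $\|\eta\|_\infty\le CZ^{-1/2}$, $B\le C$, and $D\le\|\eta\|_\infty B$. They also give $A\le C/Z$, where for the term containing $\omega'$ we integrate by parts and use $A^*(v)\le1$. By (\ref{avg2}), the transfer matrix across the interval is
\[
\exp\Bigl(i\sigma_3\int\frac{2|\omega|^2}{z}dz\Bigr)+O(Z^{-1/2}).
\]
The leading terms are unitary, so we may multiply these formulas over $Z=K,2K,4K,\dots$. We obtain
\[
\Psi|_{z=K}=e^{-i\vartheta_K\sigma_3}+O(K^{-1/2}),\qquad\vartheta_K=\int_K^\infty\frac{2|\omega|^2}{z}dz.
\]
In the same way, the transfer matrix from $z=-K$ to $z=-v\sqrt t$ is $e^{i\vartheta\sigma_3}+O(K^{-1/2})$ for some real $\vartheta$.

By (\ref{omega}) and Gronwall's inequality, the transfer matrix from $z=K$ to $z=-K$ is $T_K(c)+O_K(\eps^{1/2})$, where $T_K(c)$ is the same matrix for the constant function $\omega=c$. In appendix \ref{modelapp} we show that, uniformly for $|c|^2\le\lambda$,
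\begin{equation}\label{model}
\|T_K(c)\|\le C,\qquad r(T_K(c))=\mathcal R(c)K^{4i|c|^2}+O(K^{-1}).
\end{equation}
Multiplying the three matrices and using (\ref{phase}), we find
\[
r(0,t,-v/4)=\mathcal R(c)\,e^{4i|c|^2\log K+2i\vartheta_K}+O(K^{-1/2})+O_K(\eps^{1/2}).
\]
By (\ref{omega}),
\[
4|c|^2\log K+2\vartheta_K=4\int_1^\infty|\omega|^2\frac{dz}z+O_K(\eps^{1/2})=\Phi(v,t)+O_K(\eps^{1/2}).
\]
The lemma follows by letting $t\to\infty$ along the sequence, then $K\to\infty$, and finally $\lambda\to\infty$.
\end{proof}

Fix a good sequence. By lemma \ref{direct} and (\ref{rconv}), $\mathcal R(we^{i\Phi})\to r_\infty(-v/4)$ locally in measure. If $|r_\infty|=1$ on a set of positive measure, then along a subsequence $|w|\to\infty$ on a set of positive measure. By Fatou's lemma this contradicts $\|w\|_2\le\|u_0\|_2$. Hence $|r_\infty|<1$ almost everywhere, and $we^{i\Phi}$ converges locally in measure to
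\[
U(v):=\mathcal R^{-1}\bigl(r_\infty(-v/4)\bigr).
\]
By (\ref{bounds}) the functions $|w|^2$ are uniformly integrable and tight. Vitali's theorem gives
\begin{equation}\label{Uconv}
we^{i\Phi}\to U\quad\text{in }L^2(0,\infty)\text{ along every good sequence.}
\end{equation}
The function $\rho=|U|^2$ is given by the last expression in (\ref{rho}). By (\ref{bounds}) and Fatou's lemma, it belongs to $L^1\cap L^2$. We next determine the phase.

\begin{lemma}\label{phaselemma}
The integral (\ref{chi}) converges absolutely for almost every $v>0$, and
\[
\Phi(v,t)-2\rho(v)\log t\to\chi(v)\quad\text{in }L^1_{\rm loc}(0,\infty)\text{ as }t\to\infty.
\]
\end{lemma}
\begin{proof}
We first replace $|w|^2$ by $\rho$ in the definition of $\Phi$. Conservation of mass takes the local form $\partial_t|w|^2=-2t^{-2}\partial_y\im(\bar ww_y)$. Hence, for $t<t'$ and almost every $y>0$,
\[
\int_y^\infty\bigl(|w(y',t')|^2-|w(y',t)|^2\bigr)dy'=2\int_t^{t'}\im(\bar ww_y)(y,s)\frac{ds}{s^2}.
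\]
Let $t'\to\infty$ along a good sequence. By (\ref{Uconv}) and (\ref{diss}), the function $Q(y,t)=\int_y^\infty(|w(y',t)|^2-\rho(y'))\,dy'$ satisfies
\[
\|Q(t)\|_1\le C\int_t^\infty\eps(s)\frac{ds}{s^{3/2}}\le Ct^{-1/2}\Bigl(\int_t^\infty\eps(s)^2\frac{ds}{s}\Bigr)^{1/2}=o(t^{-1/2}).
\]
An integration by parts gives
\[
\int_{t^{-1/2}}^\infty\bigl(|w|^2-\rho\bigr)(v+h)\frac{dh}h=t^{1/2}Q(v+t^{-1/2},t)-\int_{t^{-1/2}}^\infty Q(v+h,t)\frac{dh}{h^2}.
\]
The $L^1(dv)$ norm of the right side is at most $2t^{1/2}\|Q(t)\|_1=o(1)$.

Since $4\int_{t^{-1/2}}^1dh/h=2\log t$, it remains to prove that
\begin{equation}\label{dini}
\int_0^1\|\rho(\cdot+h)-\rho\|_{L^1(\mathcal I)}\frac{dh}h<\infty
\end{equation}
for every compact interval $\mathcal I\subset(0,\infty)$. By (\ref{rho}), $\min\{\rho,\lambda\}$ is a Lipschitz function of $|r_\infty|$ with constant at most $e^{4\pi\lambda}$. Thus (\ref{rreg}) gives, for all $\lambda\ge0$,
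\[
\|\rho(\cdot+h)-\rho\|_{L^1(\mathcal I)}\le Ce^{4\pi\lambda}h^{\kappa/4}+2\|(\rho-\lambda)_+\|_1.
\]
Choose $\lambda=\frac{\kappa}{32\pi}\log\frac1h$. The first term becomes $Ch^{\kappa/8}$. The contribution of the second term to (\ref{dini}) is a constant multiple of
\[
\int_0^\infty\|(\rho-\lambda)_+\|_1\,d\lambda=\tfrac12\|\rho\|_2^2<\infty.\qedhere
\]
\end{proof}

We can now finish the proof of the theorem. Put $W=Ue^{-i\chi}$, so that (\ref{formulas}) holds. By (\ref{Uconv}), lemma \ref{phaselemma}, and dominated convergence,
\begin{equation}\label{wconv}
\bigl\|w(t)-We^{-2i\rho\log t}\bigr\|_2\to0
\end{equation}
along every good sequence. Let $t_m\to\infty$ be an arbitrary sequence, and put
\[
d_m=\Bigl(\int_{t_m}^\infty\eps(s)^2\frac{ds}s\Bigr)^{1/2}.
\]
Then $0<d_m\to0$, and there is $t_m'\in[t_m,e^{d_m}t_m]$ with $\eps(t_m')^2\le d_m$. The sequence $t_m'$ is good. By (\ref{equi}), $\|w(t_m')-w(t_m)\|_2\to0$. By dominated convergence, $\|W(e^{-2i\rho\log(t_m'/t_m)}-1)\|_2\to0$. Hence (\ref{wconv}) also holds along $t_m$.

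In view of (\ref{wdef}), summing over the edges gives (\ref{result}). Conservation of mass gives $\|W\|_2=\|u_0\|_2$. \hfill$\Box$

\subsection{The integrable case}
Consider (\ref{line}) with $\mu=\alpha=0$ and $V=0$. Then $\Psi$ is defined for all $x\in\R$, and the scattering matrix $\Psi(-\infty,t,k)$ does not depend on $t$. The proof of lemma \ref{direct} applies unchanged on $z\in\R$, with $r(-\infty,t,k)$ in place of $r(0,t,k)$. Hence $r_\infty(k)=r(-\infty,0,k)$ for almost every $k<0$. Thus $r_\infty$ is the reflection coefficient of $u_0$, and (\ref{formulas}) becomes the formula of \cite{ZM,DZ03} in our normalization.

\subsection{Comparison with the free equation}
To first order in $u_0$, the reflection coefficient of the previous subsection is $-\hat u_0(-2k)$, where $\hat u_0(\xi)=\int e^{-ix\xi}u_0\,dx$. To the same order, $\mathcal R(c)=-2\sqrt\pi e^{i\pi/4}c$ and $\chi=0$. Formula (\ref{formulas}) then gives
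\[
W(v)=(4\pi i)^{-1/2}\,\hat u_0(v/2),
\]
which is the stationary phase profile for $iu_t+u_{xx}=0$.

\appendix
\section{The a priori estimates}\label{aprioriapp}
Here we prove lemma \ref{apriori}, using a Morawetz estimate and the pseudoconformal identity of \cite{GV}. All spatial integrals are over $\Gamma$.

For $L\ge1$ let $\varphi(x)=Lx/(x+L)$, so that $\varphi(0)=0$ and $\varphi'(0)=1$. For regular solutions,
\[
\frac d{dt}\int\varphi\im(\bar uu_x)=-\im\int(2\varphi\bar u_x+\varphi'\bar u)u_t.
\]
Inserting (\ref{nls}) and integrating by parts, we obtain
\begin{align}\label{morawetz}
\frac d{dt}\int\varphi\im(\bar uu_x)={}&\int\Bigl(2\varphi'|u_x|^2+\varphi''\re(\bar uu_x)-\varphi V'|u|^2\Bigr)\\
&+\int\varphi'\Bigl(|u|^4+\frac{\mu p}{p+2}|u|^{p+2}\Bigr)+\alpha|u(0,t)|^2.\nonumber
\end{align}
Assumption (\ref{hyp}) implies $(1+x)V'\in L^1$. Hence the identity extends to $H^1$ solutions by approximation. For data in $\Sigma$ it also holds with $\varphi=x$, as we see by letting $L\to\infty$.

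We claim that
\begin{equation}\label{Vint}
\int_0^\infty\!\!\int V|u|^2\,dx\,dt<\infty.
\end{equation}
We may assume that some $V_j$ is not identically zero. Put
\begin{align*}
I_1&=\int\varphi'|u_x|^2, & I_2&=\int\frac{\varphi'|u|^2}{(x+L)^2},\\
I_3&=\int\frac{\varphi'\re(\bar uu_x)}{x+L}, & I_4&=\int\varphi|V'||u|^2.
\end{align*}
Since $\varphi'=L^2(x+L)^{-2}$, an integration by parts gives $I_2=\frac n{3L}|u(0,t)|^2+\frac23I_3$. Combined with $I_3\le\frac13I_1+\frac34I_2$, this yields
\[
I_3\le\tfrac23I_1+\tfrac n{2L}|u(0,t)|^2,\qquad I_2\le\tfrac49I_1+\tfrac{2n}{3L}|u(0,t)|^2.
\]
The right side of (\ref{morawetz}) is therefore at least
\[
2I_1-2I_3+I_4\ge\tfrac23I_1+I_4-\tfrac nL|u(0,t)|^2.
\]
Now $\varphi\ge x/(1+x)$, $\varphi'\ge(1+x)^{-2}$, and $|V_j'|$ has a positive lower bound on some interval. Hence $|u(0,t)|^2\le C_0(I_1+I_4)$, with $C_0$ independent of $L$. Fix $L\ge\max\{1,3nC_0\}$. Then the right side of (\ref{morawetz}) is at least $\frac13(I_1+I_4)$, while $\int V|u|^2\le CI_2\le C(I_1+I_4)$. The quantity $\int\varphi\im(\bar uu_x)$ is bounded by conservation of mass and energy. This proves (\ref{Vint}).

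Let $Y=\int x\im(\bar uu_x)$ and let $\mathcal H$ denote the energy. By (\ref{wdef}), $\|(x+2it\partial_x)u\|_2^2=4t\eps^2$. Thus
\[
4t(\eps^2+t\mathcal P)=\|xu\|_2^2-4tY+4t^2\mathcal H.
\]
We differentiate, using (\ref{variance}) and (\ref{morawetz}) with $\varphi=x$, and find
\[
\frac d{dt}(\eps^2+t\mathcal P)+\frac{\eps^2}t=\int(V+xV')|u|^2-\frac{\mu(p-2)}{p+2}\int|u|^{p+2}\le\int V|u|^2.
\]
By (\ref{Vint}), this gives (\ref{diss}) and
\begin{equation}\label{pc}
\eps(t)^2+t\mathcal P(t)\le C,\qquad t\ge1.
\end{equation}

In particular $\|w\|_4\le C$, and $\|w\|_\infty^3\le3\|w\|_4^2\|w_y\|_2\le Ct^{1/2}$. Also $\|yw\|_2=t^{-1}\|xu\|_2\le C$ by (\ref{variance}). This proves (\ref{bounds}).

For $R=3t^{3/5}$ we have
\begin{align*}
4t^2\int_{x<R}|u_x|^2&\le2\|(x+2it\partial_x)u\|_2^2+2\int_{x<R}x^2|u|^2\\
&\le Ct+CR^{5/2}\|u\|_4^2\le Ct,
\end{align*}
which together with (\ref{pc}) proves (\ref{local}).

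Finally, the equation for $w$ has the following weak form, for $\psi\in H^1(\Gamma)$:
\begin{align*}
i\frac d{ds}\int w(s)\bar\psi={}&\frac1{s^2}\int w_y\bar\psi_y+\frac\alpha s\,w(0,s)\overline{\psi(0)}\\
&+\int\Bigl(V(sy)+\frac2s|w|^2+\mu s^{-p/2}|w|^p\Bigr)w\bar\psi.
\end{align*}
For $\psi=w(s)$, each term on the right is nonnegative and at most $C/s$, by (\ref{pc}). Now take $\psi=w(t)$ with $t\le s\le2t$. By H\"older's inequality and $V(sy)\le V(ty)$, each term is at most $C/t$ in modulus. Since $\|w\|_2$ is constant,
\[
\|w(t')-w(t)\|_2^2=2\re\int\bigl(w(t)-w(t')\bigr)\overline{w(t)}\le C(t'-t)/t,
\]
which is (\ref{equi}). \hfill$\Box$

\section{The model problem}\label{modelapp}
Here we verify (\ref{model}). The computation is the classical one of Zener \cite{Z}. Let $\nu=2|c|^2$ and $\xi=e^{-i\pi/4}z/\sqrt2$. The parabolic cylinder functions $D_a$ satisfy
\[
(e^{\xi^2/4}D_a)'=ae^{\xi^2/4}D_{a-1},\qquad(e^{-\xi^2/4}D_{a-1})'=-e^{-\xi^2/4}D_a.
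\]
It follows that
\[
\psi_1=-\sqrt2\,e^{i\pi/4}c\,e^{-\xi^2/4}D_{-1-i\nu}(\xi),\qquad\psi_2=e^{\xi^2/4}D_{-i\nu}(\xi)
\]
solve the system $\partial_z\psi_1=ce^{iz^2/4}\psi_2$, $\partial_z\psi_2=\bar ce^{-iz^2/4}\psi_1$.

As $|\xi|\to\infty$, locally uniformly in $a$, we have \cite[\S16.5]{WW}
\begin{align*}
D_a(\xi)&\sim\xi^ae^{-\xi^2/4}, &&\arg\xi=-\tfrac\pi4,\\
D_a(\xi)&\sim\xi^ae^{-\xi^2/4}-\frac{\sqrt{2\pi}\,e^{i\pi a}}{\Gamma(-a)}\,\xi^{-a-1}e^{\xi^2/4}, &&\arg\xi=\tfrac{3\pi}4,
\end{align*}
where each term has relative error $O(\xi^{-2})$. Let $K_1=K/\sqrt2$. Up to errors $O(K^{-1})$,
\begin{align*}
\psi_1(K)&=0, &\psi_2(K)&=e^{-\pi\nu/4}K_1^{-i\nu},\\
\psi_1(-K)&=-\frac{2\sqrt\pi\,e^{i\pi/4}e^{\pi\nu/4}c}{\Gamma(1+i\nu)}K_1^{i\nu}, &\psi_2(-K)&=e^{3\pi\nu/4}K_1^{-i\nu}.
\end{align*}
The matrix $\mathcal Y=\bigl(\begin{smallmatrix}\bar\psi_2&\psi_1\\ \bar\psi_1&\psi_2\end{smallmatrix}\bigr)$ is a fundamental solution, so $T_K(c)=\mathcal Y(-K)\mathcal Y(K)^{-1}$. By (\ref{Rdef}), the first row of $T_K(c)$ is therefore
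\[
e^{\pi\nu}\bigl(1,\;\mathcal R(c)K^{2i\nu}\bigr)+O(K^{-1}).
\]
Since $T_K(c)\in SU(1,1)$, this proves (\ref{model}). \hfill$\Box$

\end{document}
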